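\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\def\ni{\noindent}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bP{{\bf P}}
\def\bB{{\bf B}}
\def\Gr{{\bf Gr}}
\def\oG{{\overline{\mathscr G}}}
\def\oGa{{\overline\Gamma}}
\def\oLa{{\overline\Lambda}}
\def\oP{{\overline P}}
\def\cR{{\mathscr R}}
\def\fg{{\mathfrak g}}
\def\SL{{\rm SL}}
\def\Sp{{\rm Sp}}
\def\SO{{\rm SO}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\sect}[1]{\vskip5mm\begin{center}{\bf #1}\end{center}\vskip2mm}
\newcommand{\no}[1]{\vskip2mm\ni{\bf #1.}}

\begin{document}
\title[Nonexistence of fake compact hermitian symmetric spaces]
{Nonexistence of fake compact hermitian symmetric spaces with a factor of type other than $A_n$ $(n\le 4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
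\maketitle

\ni{\bf Abstract.} {\it Prasad and Yeung proved that a fake compact hermitian symmetric space whose fundamental group is an irreducible arithmetic lattice is of type $A_n$ with $n\le 4$. We remove both hypotheses on the lattice: every irreducible factor of every fake compact hermitian symmetric space is of one of these types. We also treat non-hermitian spaces of nonzero Euler-Poincar\'e characteristic. If non-arithmetic real hyperbolic lattices are left aside, the only further factor which can occur is the $4$-sphere. The proof combines the covolume estimates of Prasad and Yeung with the index theorem, variations of Hodge structure, and the congruence subgroup property of groups of type $B_2$.}

\vskip2mm
\ni{\it Keywords:} locally symmetric spaces, reducible lattices, arithmeticity, volume formula.

\vskip2mm
\ni{\it AMS 2020 Mathematics subject classification:} Primary 22E40, 11F06; Secondary 11F75, 32M15

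\sect{1. Introduction}

\no{1.1} Let $X$ be a symmetric space of non-compact type, $\oG$ the identity component of its isometry group, and $X_u$ its simply connected compact dual. We always assume that $\chi(X_u)\ne0$. This means that $\oG$ has a compact Cartan subgroup, and it holds whenever $X$ is hermitian. A {\it factor} of $X_u$ will mean an irreducible factor, and its {\it type} is the Killing-Cartan type of its isometry group. The possible factors of type $A_n$ with $n\le4$ are
$$\bP^1,\quad \bP^2,\quad \bP^3,\quad \Gr_{2,4},\quad \bP^4,\quad \Gr_{2,5}.\leqno{(*)}$$
Those of type $B_2$ are the complex quadric ${\bf Q}^3$ and the sphere ${\bf S}^4$.

\no{1.2} Let $\Pi$ be a torsion-free cocompact lattice in $\oG$. As in [PY3], 1.2, we call $X/\Pi$ a {\it fake $X_u$} if it has the Betti numbers of $X_u$. An equivalent condition is that every harmonic form on $X/\Pi$ comes from a $\oG$-invariant form on $X$.

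There is a decomposition $\oG=\oG_1\times\cdots\times\oG_t$ such that each $N_j=\Pi\cap\oG_j$ is an irreducible cocompact lattice in $\oG_j$ ([Rag], 5.22). The projection $\Gamma_j$ of $\Pi$ to $\oG_j$ contains $N_j$ as a normal subgroup of finite index. We call $\Gamma_1,\dots,\Gamma_t$ the {\it components} of $\Pi$. They may have torsion, so a fake space with $t>1$ need not be a product of fake spaces. For example, there is no fake $\bP^1$, but there are many fake $\bP^1\times\bP^1$ with $t=2$; see [BCG].

\no{1.3} Prasad and Yeung showed in [PY2] and [PY3] that if $X$ is hermitian and $\Pi$ is {\it irreducible and arithmetic}, then a fake $X_u$ is of type $A_n$ with $n\le4$. In [PY1] and [PY2] they constructed fake $\bP^2$, $\bP^4$ and $\Gr_{2,5}$, and in [PY4] they reduced type $A_3$ to a few candidates. Irreducible spaces of type $A_1$ are studied in [Dz]. Klingler [Kl] and Yeung [Y] proved that fake projective planes are arithmetic. Outside the hermitian case, Emery [E], completing work of Belolipetsky [Be], proved that there is no arithmetic fake ${\bf S}^{2n}$ for $n>2$. For the covolumes of quaternionic hyperbolic lattices see [EK].

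\no{1.4} Our main result makes no assumption of irreducibility or arithmeticity.

\vskip2mm
\ni{\bf Theorem 1.} {\it Let $X$ be hermitian. If a fake $X_u$ exists, then every factor of $X_u$ is of type $A_n$ with $n\le4$.}
\vskip2mm

It is a special case of the next theorem, whose hypothesis on the components is vacuous when $X$ is hermitian.

\vskip2mm
\ni{\bf Theorem 2.} {\it Let $X/\Pi$ be a fake $X_u$, where $\chi(X_u)\ne0$. Assume that each component of $\Pi$ which acts on a real hyperbolic space of dimension at least $4$ is arithmetic. Then every factor of $X_u$ is either ${\bf S}^4$ or one of the six spaces $(*)$.}
\vskip2mm

In particular there is no fake Cayley plane, and no fake quaternionic projective space of quaternionic dimension greater than $1$. A product of fake spaces is fake, and a hermitian fake space has even complex dimension (2.1). So Theorem 1 and the examples recalled above give the following.

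\vskip2mm
\ni{\bf Corollary.} {\it Let $X_u$ be hermitian, with no factor of type $A_3$. A fake $X_u$ exists if and only if $X_u$ is a product of copies of $\bP^1\times\bP^1$, $\bP^2$, $\bP^4$ and $\Gr_{2,5}$.}
\vskip2mm

This falls short of a complete list: we do not decide which spaces with a factor of type $A_3$, or with a factor ${\bf S}^4$, have fakes. The latter question includes the existence of hyperbolic rational homology $4$-spheres.

\no{1.5} The proof runs as follows. In \S2 we show that the covolume of each component $\Gamma_j$ is the reciprocal of an integer $m_j$. In \S3 we prove that components acting on a complex ball of dimension greater than $1$ are arithmetic. The estimates of Prasad and Yeung, including their machine computations, can then be applied to one component at a time (\S4).

These estimates do not exclude ${\bf Q}^3$. It is excluded in [PY3] because its dimension is odd, and this argument is lost when other components are present. To replace it, we show in \S5 that no prime $p\ge13$ divides any $m_j$. This restricts the finite groups $\Gamma_j/N_j$. In \S6 we use the congruence subgroup property to show that a component belonging to ${\bf Q}^3$ has no torsion-free normal subgroup of the required kind.

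From now on $X/\Pi$ is a fake $X_u$ satisfying the hypothesis of Theorem 2.

\sect{2. Preliminaries}

\no{2.1} For a cocompact lattice $\Delta$ in $\oG$, let $\chi(\Delta)$ be its orbifold Euler-Poincar\'e characteristic, and put
$$\mu(\Delta)=|\chi(\Delta)|/\chi(X_u).$$
The sign of $\chi(\Delta)$ is $(-1)^{(\dim X)/2}$, where $\dim X$ is the real dimension. Since $\chi(X_u)>0$, we have $\mu(\Pi)=1$, and $(\dim X)/2$ is even.

Let $T$ be a compact Cartan subgroup of $\oG$. Then $\oG/T$ is an open orbit in the complex flag variety $\mathscr F$. If $\Delta$ is torsion-free, its quotient $Z_\Delta$ by $\Delta$ is a compact complex manifold. For a polynomial $c$ in the Chern classes of homogeneous bundles, Hirzebruch's proportionality principle (see [GrS], \S7) gives
\begin{equation}\label{prop}
\int_{Z_\Delta}c=\pm\,\mu(\Delta)\int_{\mathscr F}c.
\end{equation}
The Todd genus of $\mathscr F$ is $1$. So by the index theorem, {\it $\mu(\Delta)$ is an integer if $\Delta$ is torsion-free.}

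It follows that if a prime $p$ divides the denominator of $\mu(\Delta)$, then $\Delta$ has an element of order $p$. To see this, take a finite quotient of $\Delta$ with torsion-free kernel, and consider the inverse image of a Sylow $p$-subgroup.

\no{2.2} For $I\subset\{1,\dots,t\}$, let $I'$ be its complement, $\oG_I=\prod_{j\in I}\oG_j$, and $X_I$ the symmetric space of $\oG_I$. Let $\Gamma_I$ be the projection of $\Pi$ to $\oG_I$. Put $N_I=\Pi\cap\oG_I$ and $m_I=1/\mu(\Gamma_I)$.

\begin{prop}\label{comp}
{\rm(i)} $m_I$ is an integer, and equals $\mu(N_{I'})$.

\ni{\rm(ii)} The order of every finite subgroup of $\Gamma_I$ divides $m_I$.

\ni{\rm(iii)} $H^*(\Gamma_I,\bC)$ is spanned by the classes of the $\oG_I$-invariant forms.

\ni{\rm(iv)} If $(\dim X_I)/2$ is odd, then $m_I\ge2$ and $\mu(N_I)\ge2$.

\ni{\rm(v)} For each $j$, the index $[\Gamma_j:N_j]$ divides $m_1\cdots m_t$.
\end{prop}

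\begin{proof}
The exact sequence $1\to N_{I'}\to\Pi\to\Gamma_I\to1$ gives $\mu(N_{I'})\mu(\Gamma_I)=1$. As $N_{I'}$ is torsion-free, (i) follows from 2.1.

Let $A\subset\Gamma_I$ be finite. The projection to $\oG_{I'}$ of its inverse image in $\Pi$ has finite kernel, so it is injective. The image is a torsion-free lattice with $\mu=m_I/\#A$. This proves (ii).

A $\Gamma_I$-invariant harmonic form on $X_I$ pulls back to a harmonic form on $X/\Pi$, which gives (iii).

If $m_I=1$, then $\Gamma_I$ is torsion-free by (ii), and $\chi(\Gamma_I)>0$ by (iii). So $(\dim X_I)/2$ is even. Applying this to both $I$ and $I'$ we obtain (iv).

Finally, let $I=\{j\}'$. By (i), $[\Gamma_j:N_j]=m_jm_I$. Moreover $m_I$ divides $\prod_{i\in I}m_i$, because $\Gamma_I$ has finite index in $\prod_{i\in I}\Gamma_i$.
\end{proof}

\sect{3. Components acting on a complex ball}

\begin{prop}\label{ball}
A component $\Gamma$ of $\Pi$ which is a lattice in ${\rm PU}(n,1)$, $n\ge2$, is arithmetic.
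\end{prop}

As in [Kl] and [Y], we study the Galois conjugates of $\Gamma$. The use of integrality and Hodge theory in 3.1 follows [BU]. The factorization of Chern polynomials in 3.2 is a device used by Tango [T] for maps from projective spaces to Grassmannians.

\no{3.1} Let $\widetilde\Gamma$ be the inverse image of $\Gamma$ in ${\rm SU}(n,1)$, and $V$ its standard representation. Choose a torsion-free normal subgroup $\Gamma'$ of finite index in $\widetilde\Gamma$, and let $Y=\bB^n/\Gamma'$. Let $\mathscr L$ be the tautological line bundle on the ball $\bB^n$, $\omega$ its Chern form, and $h$ the class of $\omega$ on $Y$. By Proposition \ref{comp}(iii), the Chern classes of any $\widetilde\Gamma$-equivariant bundle lie in $\bQ[h]/(h^{n+1})$.

By Weil's rigidity theorem, $H^1(\Gamma',\mathfrak{sl}(V))=0$. The same holds for the conjugate $V^\sigma$ under any automorphism $\sigma$ of $\bC$. An irreducible local system with trivial determinant and this vanishing property, on a smooth projective variety, is defined over a ring of algebraic integers ([EG], Theorem 1.1). It also underlies a polarized complex variation of Hodge structure, whose Hodge decomposition is unique up to a shift ([S], \S4). By uniqueness, the variation on $V^\sigma$ is $\widetilde\Gamma$-equivariant.

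Thus the numbers ${\rm tr}\,{\rm Ad}\,\gamma$, $\gamma\in\Gamma$, are algebraic integers, and they generate a number field $k$. By the criterion of Mostow and Vinberg ([DM], 12.2.8), $\Gamma$ is arithmetic if $V^\sigma$ is unitary whenever $\sigma|_k\ne{\rm id}$. So we assume that $V^\sigma$ is not unitary, and prove that $\sigma|_k={\rm id}$.

\no{3.2} Let $E$ be the smallest nonzero term of the Hodge filtration of $V^\sigma$, and $E'=V^\sigma/E$. Their ranks $a,b$ are positive, and $a+b=n+1$. For a tangent vector $v$, the Higgs field gives a map $\theta(v)$ from $E$ to the next Hodge bundle $E_1\subset E'$. By Griffiths' formula, the curvature $\Theta$ of $E$ satisfies
\begin{equation}\label{curv}
\langle\Theta(v,\bar v)e,e\rangle=|\theta(v)e|^2 .
\end{equation}
We normalize the metric of $\bB^n$ to be the euclidean one at the origin. Then the corresponding expression for $\mathscr L$ is $|v|^2|e|^2$. Since $V^\sigma$ is irreducible, $\theta$ does not vanish identically. Hence $c_1(E)=\kappa h$ with $\kappa$ a positive rational number.

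Factor the Chern polynomials over $\bC$:
$$c(E)=\prod_{i\le a}(1+x_ih),\qquad c(E')=\prod_{i>a}(1+x_ih).$$
As $V^\sigma$ is flat, their product is $1$ modulo $h^{n+1}$. So $x_1,\dots,x_{n+1}$ are the $(n+1)$-th roots of a rational number, which is nonzero because $\kappa\ne0$. In particular they are distinct, and have a common absolute value $\lambda>0$. The top Chern classes show that $\lambda^a$ and $\lambda^b$ are rational. So is $\lambda^2$, because $\sum_{i\le a}x_i^{-1}=\kappa/\lambda^2$.

\no{3.3} We claim that $\lambda\ge1$.

Let $\xi$ be a virtual $\Gamma$-equivariant bundle on $\bB^n$ with ${\rm ch}(\xi)=ch^n$. Pull it back to $Z_\Pi$. The fibres of $\mathscr F\to\bP^n$ have Todd genus $1$, so by \eqref{prop} the index of the pull-back is $\pm c$. Hence
\begin{equation}\label{int}
c\in\bZ.
\end{equation}

Suppose that $\xi$ is only $\widetilde\Gamma$-equivariant. Write $\xi=\sum_{j=1}^{n+1}\xi_j$, where a central element $\zeta$ acts on $\xi_j$ by $\zeta^{-j}$. Let $\psi^j$ be the Adams operations. Then $\sum\xi_j\cdot\psi^j(V)$ is $\Gamma$-equivariant, and its Chern character is $(n+1)ch^n$. So in this case $(n+1)c\in\bZ$.

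For any bundle $A$, the Chern character of $\sum(-1)^i\bigwedge^iA^*$ begins with the top Chern class of $A$. So we can apply these remarks to any product of top Chern classes of total degree $n$. From $c_a(E)h^{b-1}$ and $c_b(E')h^{a-1}$ we find that $(n+1)\lambda^a$ and $(n+1)\lambda^b$ are integers.

Assume that $\lambda<1$. Then $v_p(\lambda^2)=-f<0$ for some prime $p$. Put $s=\max(a,b)\ge2$. Then $p^{fs/2}$ divides $a+b\le2s$. If $f\ge2$, this forces $p=a=b=2$. If $f=1$, then $a$ and $b$ are even. In that case $p$ is not odd, since $3^{s/2}>s$, and for $p=2$ the possibilities for $\{a,b\}$ are $\{2,2\}$, $\{4,4\}$, $\{2,6\}$ and $\{8,8\}$. In all cases $p=2$, $a$ is even, and $n+1$ is a power of $2$.

So $\kappa/\lambda$ is a sum of distinct roots of unity of $2$-power order. It is real and has rational square, so it lies in $\bQ$ or in $\bQ\sqrt2$. The normalized trace to $\bQ(\sqrt2)$ kills the roots of order $4$ or at least $16$, and sends those of order $8$ to $\pm1/\sqrt2$. As $\kappa/\lambda$ is a positive algebraic integer, it must be $1$ or $\sqrt2$. Hence $v_2(\kappa)\le0$.

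Now choose $u\in\bZ$ so that the center of $\widetilde\Gamma$ acts trivially on $V^\sigma\otimes\mathscr L^u$. Applying \eqref{int} to $c_b(E'\otimes\mathscr L^u)\,c_1(\det(E\otimes\mathscr L^u))^{a-1}$, we see that
$$(\kappa+au)^{a-1}\prod_{i>a}(x_i+u)$$
is an integer. But its $2$-adic valuation is at most $-fb/2$. This contradiction proves the claim.

\no{3.4} For a unit vector $e$ in a fibre of $E$, let $\omega_e=\frac{i}{2\pi}\langle\Theta e,e\rangle$. By \eqref{curv} it is a semi-positive $(1,1)$-form of rank at most ${\rm rank}\,E_1\le b$. Let $t_1,\dots,t_b$ be its $b$ largest eigenvalues relative to $\omega$. Then
$$\binom nb\,\omega_e^b\wedge\omega^{n-b}=t_1\cdots t_b\,\omega^n.$$
For an $a\times a$ matrix $A$, the mean of $\langle Ae,e\rangle^b$ over the unit sphere is ${\rm tr}({\rm Sym}^bA)/\binom nb$. So the mean of $\binom nb\omega_e^b$ represents the complete symmetric polynomial of degree $b$ in the Chern roots of $E$. This class is $(-1)^bc_b(E')=\pm\lambda^bh^b$. Therefore
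\begin{equation}\label{mean}
\text{the mean of $t_1\cdots t_b$ over the unit sphere bundle of $E$ is $\lambda^b\ge1$.}
\end{equation}

In particular $E_1$ has rank $b$, so there are only two Hodge bundles. The period map is then a holomorphic map from $\bB^n$ to the domain of $b\times a$ matrices of operator norm less than $1$, and its differential is $\theta$. Move a point and its image to the origins. The Schwarz lemma gives $|\theta(v)e|\le|v||e|$, so every $t_i\le1$. By \eqref{mean}, all the $t_i$ are identically $1$.

It follows that for $e\in E$ and $\varphi\in E'^*$, the covector $v\mapsto\varphi(\theta(v)e)$ has length $|e||\varphi|$. A hermitian form on $E\otimes E'^*$ is determined by its values on decomposable tensors. Hence $\theta$ embeds $E\otimes E'^*$ isometrically in the cotangent space, and $ab\le n=a+b-1$. So $a=1$ or $b=1$, and the period map is a local isometry of $\bB^n$ to itself, hence an isometry. It intertwines the two actions of $\Gamma$. Thus $\sigma$ fixes every ${\rm tr}\,{\rm Ad}\,\gamma$, and Proposition \ref{ball} is proved.

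\no{3.5} An irreducible lattice is arithmetic unless it acts on a real or complex hyperbolic space ([Marg], [Co], [GS]). By Proposition \ref{ball} and the hypothesis of Theorem 2, {\it every component of $\Pi$ is therefore Fuchsian or arithmetic.}

\sect{4. Arithmetic components}

\no{4.1} Let $\Gamma=\Gamma_j$ be an arithmetic component and $m=m_j$. It is defined by an absolutely simple simply connected group $G$, anisotropic over a totally real field $k$ of degree $d$ and discriminant $D_k$. Let $n$ be the absolute rank of $G$, $C$ its center, and $r$ the number of real places where it is non-compact. If $G$ is an outer form, let $\ell$ be the associated quadratic or cubic extension of $k$ ([PY3], 1.5). At each real place $G$ is an inner twist of the compact form. So, as in the hermitian case, $\ell$ is totally complex for $A_n$, for $E_6$ and for $D_n$ with $n$ odd, and is totally real otherwise.

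Let $\oGa$ be a maximal lattice of $\oG_j$ containing $\Gamma$. It is the normalizer of the image $\oLa$ of a principal arithmetic subgroup $\Lambda=G(k)\cap\prod_vP_v$. Here $v$ runs over the nonarchimedean places and the $P_v$ are parahoric. Moreover $\Lambda$ is the full inverse image of $\oGa$ in $G(k)$ ([BP], 1.4). Prasad's volume formula [P], in the form of [PY3], 2.3--2.9, gives
\begin{equation}\label{vol}
\frac1{m\,[\oGa:\Gamma]}=\frac{\mu(\oLa)}{[\oGa:\oLa]},\qquad
\mu(\oLa)=\#C(k)\cdot\cR\prod_ve'(P_v).
\end{equation}
The $e'(P_v)$ are positive integers, and every prime divisor of $[\oGa:\oLa]$ divides the order of $C$. For an inner form with exponents $f_1,\dots,f_n$,
\begin{equation}\label{R}
\cR=2^{-dn}\prod_i|\zeta_k(-f_i)|>D_k^{(\dim G)/2}\Big(\prod_i\frac{f_i!}{(2\pi)^{f_i+1}}\Big)^d.
\end{equation}
For type $A_2$ we have $\cR=2^{-2d}|\zeta_k(-1)\zeta_{\ell|k}(-2)|$, where $\zeta_{\ell|k}=\zeta_\ell/\zeta_k$. For type $A_3$ there is a further factor $2^{-d}\zeta_k(-3)$. From \eqref{vol} we get
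\begin{equation}\label{num}
\text{every prime dividing the numerator of $\cR$ divides the order of $C$.}
\end{equation}

\no{4.2} Prasad and Yeung draw their numerical conclusions from the condition that $1/\mu(\oGa)$ is an integer. They use \eqref{vol}, together with a bound for $[\oGa:\oLa]$. The bound is obtained by embedding $\oGa/\oLa$ in $H^1(k,C)$ and imposing conditions at the nonarchimedean places ([BP], 2.9). Neither ingredient depends on $r$ or on the real forms of $G$. So the following results of theirs apply to $\Gamma$. (In (a), the symmetric space is automatically hermitian.)

\vskip1mm
(a) If $G$ is of type $A_n$, then $n\le4$. If $n=4$ then $d=1$, and if $n=3$ then $d\le2$ ([PY2], Theorems 1 and 2; [PY3], Proposition 3 and \S9). If $n=2$ and $d\ge3$, then $(k,\ell)$ is in the list of [PY1], 8.2, and in particular no prime $p\ge13$ divides $D_k$.

(b) If $d>1$, then $G$ is not of type $D_n$ $(n\ge4)$, $E_6$ or $E_7$ ([PY3], \S5, 6.4 and 7.3).

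(c) If $d>1$ and $G$ is of type $B_n$ or $C_n$ $(n\ge2)$, then $d=2$. Moreover, either $n\in\{5,6\}$ and $D_k=5$, or $n=2$ and $D_k\le44$ ([PY3], 4.2 and 4.4).
\vskip1mm

The cases left in (c) are those which [PY3], 4.3, discards by the parity of the dimension.

\begin{prop}\label{types}
Either $G$ is of type $A_n$ with $n\le4$, or $G$ is of type $B_2$, $k=\bQ(\sqrt5)$ and $r=1$. In the second case $\cR=1/28800$.
\end{prop}

\begin{proof}
Assume that $G$ is not of type $A_n$. If $r=d$, then some vertex of the Dynkin diagram is distinguished in the Tits index of $G$ at every place. For $B_n$ take the first vertex, and for $C_n$ and $D_n$ the second. For $E_6$ and $E_7$ take the vertex adjacent to the lowest root. The Hasse principle ([PR1], Proposition 7.1) then makes $G$ isotropic, which it is not. The same conclusion holds for $G_2$, $F_4$ and $E_8$ if $d=1$, since these groups split at every nonarchimedean place. Hence $d>1$, and (b) and (c) apply. In case (c) we also get $r=1$.

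For $G_2$, $F_4$ and $E_8$ the center is trivial, so $1/\cR$ is an integer. By \eqref{R}, $D_k^{1/d}$ is less than $4.13$, $2.22$ and $1$ respectively. By [PY3], Proposition 2, only $G_2$ remains, with $D_k=5,8,12,13,17$ or $49$. The tables in [PY3], 4.4, show that the numerator of $\cR$ is then divisible by $67$, $361$, $1681$, $33463$, $5791$ or $7393$ respectively. This is impossible.

For $D_k=5$ we have $\zeta_k(-5)=67/630$, and the denominator of $\zeta_k(1-2i)$ has no prime divisor greater than $4i+1$. So \eqref{num} excludes $n=5,6$ in (c).

Let $n=2$. By Siegel's formulae, $60\zeta_k(-1)$ is an integer, and
$$120\,\zeta_k(-3)=\sum_{x^2<D_k,\ x\equiv D_k\,(2)}\sigma_3\Big(\frac{D_k-x^2}4\Big).$$
The values of this sum are as follows.
$$\begin{array}{cccccccc}
D_k:&5&8&12&13&17&21&24\\
&2&11&46&58&164&308&522\\[1mm]
D_k:&28&29&33&37&40&41&44\\
&904&942&1692&2258&3154&3584&4306.
\end{array}$$
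Every value but the first has a prime divisor greater than $5$. By \eqref{num}, $D_k=5$, and then $\cR=2^{-4}\cdot\frac1{30}\cdot\frac1{60}$.
\end{proof}

\sect{5. The prime divisors of $m_j$}

\begin{prop}\label{primes}
No prime $p\ge13$ divides any $m_j$. Consequently, no such prime divides any $[\Gamma_j:N_j]$.
\end{prop}

The second assertion follows from the first by Proposition \ref{comp}(v). Suppose that $p\ge13$ divides $m=m_j$. By 2.1, $\Gamma=\Gamma_j$ has an element of order $p$. If $\Gamma$ is arithmetic, this lifts to an element of order $p$ in $G(k)$, since $p$ is prime to the order of $C$. By \eqref{vol} and Proposition \ref{types}, $G$ is not of type $B_2$. We take up the other cases in turn.

\no{5.1} {\it $\Gamma$ Fuchsian} (compare the lists in [BCG]). By Proposition \ref{comp}, $\Gamma$ has genus $0$ and its cone orders $e_i$ divide $m$. One of them is divisible by $p$, and
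$$\sum(1-1/e_i)=2+2/m\le2+2/13.$$
So there are exactly three cone points, say with $p\,|\,e_3$. Then $10/13\le1/e_1+1/e_2<1$, which gives $\{e_1,e_2\}=\{2,3\}$. Hence $2/m=1/6-1/e_3\ge7/78$, and $m\le22$. This is impossible, as $6p$ divides $m$.

\no{5.2} {\it $G$ of type $A_n$, $2\le n\le4$.} The reduced characteristic polynomial of an element of order $p$ shows that $[\ell(\zeta_p):\ell]\le n+1$. So $\ell_0=\ell\cap\bQ(\zeta_p)$ has degree at least $(p-1)/(n+1)>2$. Therefore $\ell_0\cap k\ne\bQ$, so $d>1$ and $p$ divides $D_k$. By 4.2(a), $d=2$ and $n\le3$. Thus $\ell=\ell_0$ and $p\le17$. The quartic subfield of $\bQ(\zeta_{17})$ is real, so $p=13$ and $k=\bQ(\sqrt{13})$. Here
$$\zeta_k(-1)=\frac16,\qquad\zeta_{\ell|k}(-2)=\frac{|54+120i|^2}{13^2}=\frac{1332}{13},\qquad\zeta_k(-3)=\frac{29}{60}.$$
So $37$ divides the numerator of $\cR$, contrary to \eqref{num}.

\no{5.3} {\it $G$ of type $A_1$.} Now $k$ contains $k_0=\bQ(\zeta_p+\zeta_p^{-1})$, and so has no prime of norm $2$. Put $\delta=D_k^{1/d}$. Let $h_k$ be the class number, and $h_2^+$ the order of the $2$-torsion of the narrow class group. By Borel's formula for the least covolume in a commensurability class ([B]; see also [Dz], \S3),
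$$\mu(\Gamma)\ge\frac{2^{1-d}|\zeta_k(-1)|}{h_2^+}\prod_v\frac{q_v-1}2 .$$
Here $q_v$ is the norm of $v$, and $v$ runs over the primes ramified in the quaternion algebra. The functional equation then gives
\begin{equation}\label{A1}
1\ge\frac{2\zeta_k(2)}{h_2^+}\Big(\frac{\delta^{3/2}}{4\pi^2}\Big)^d.
\end{equation}

Suppose first that $d\le11$. Then $k=k_0$ and $p\le23$. The class number of $\bQ(\zeta_p)$ is odd, so $h_2^+=1$. If $p\ge17$, then $\delta^{3/2}\ge17^{21/16}>41$, contrary to \eqref{A1}. If $p=13$, then $\zeta_k(-1)=152/39$, contrary to \eqref{num}.

Now let $d\ge12$. The theorem of Armitage and Fr\"ohlich [AF] gives $h_2^+\le2^{d/2}h_k$. Hence
\begin{equation}\label{A1b}
h_k\ge2\zeta_k(2)\,(\delta^{3/2}/55.84)^d.
\end{equation}
The regulator $R_k$ satisfies $h_kR_k\le4\zeta_k(2)(\delta/2\pi)^d$ by the Brauer-Siegel bound ([PY3], 4.1). It also satisfies $R_k\ge0.0062\,e^{0.738d}$ ([F], p.\,620). Together with \eqref{A1b}, these give $(\delta^{1/2}/4.25)^d\le323$, so $\delta<48$.

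A totally real field of degree at least $12$, $21$ or $800$ has root discriminant greater than $14.7$, $22$ or $55$ respectively ([Mart], Table IV). We apply this to the Hilbert class field of $k$, which has degree $dh_k$ and root discriminant $\delta$. First we get $h_k\le66$, and then \eqref{A1b} gives $\delta<18$. Hence $h_k=1$, and now \eqref{A1b} gives $\delta<14.7$. This is impossible for $d\ge12$, and Proposition \ref{primes} is proved.

\sect{6. $G$ of type $B_2$}

By 3.5 and Proposition \ref{types}, it remains to exclude a component $\Gamma=\Gamma_j$ in $\SO(3,2)^\circ$. Assume that there is one, and put $N=N_j$ and $m=m_j$. Then $k=\bQ(\sqrt5)$ and $G={\rm Spin}(W)$, where $W$ is a quadratic space over $k$ with signatures $(3,2)$ and $(5,0)$.

\no{6.1} We first show that $m\ge3$. By Proposition \ref{comp}(iv), we need only exclude $m=2$. In that case, let $Y=X_j/N$ and $F=\Gamma/N$. By Proposition \ref{comp}(ii), the stabilizers in $F$ of the points of $Y$ have order at most $2$. So the fixed sets of the nontrivial elements of $F$ are pairwise disjoint, and $F$ acts by $-1$ on their normal bundles. Their components are points, totally geodesic curves dual to conics in ${\bf Q}^3$, and totally geodesic surfaces dual to hyperplane sections.

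Suppose that surfaces occur. Their union $D$ is a smooth $F$-invariant divisor. By Proposition \ref{comp}(iii), its class is a positive multiple of the canonical class $K_Y$. But by proportionality its normal bundle has class $-\frac13K_Y|_D$. So there are no surfaces.

Let $\nu$ be the number of isolated fixed points, and $\eta\le0$ the total Euler-Poincar\'e characteristic of the fixed curves. By proportionality, $\chi(\mathscr O_Y)=\chi(Y)/4$, and the normal bundle of a fixed curve $B$ has degree $2\chi(B)$. So $B$ contributes $\frac14(\frac12\chi(B)+\chi(B))$ to the holomorphic Lefschetz formula. We average the topological and holomorphic Lefschetz formulae over $F$, and use Proposition \ref{comp}(iii). This gives
$$4\,\#F=\chi(Y)+\eta+\nu,\qquad \#F=\tfrac14\chi(Y)+\tfrac38\eta+\tfrac18\nu.$$
Hence $4\,\#F=\chi(Y)+2\eta$, which is negative. Thus $m\ge3$.

\no{6.2} Let $\Sigma$ be the set of nonarchimedean places at which $G$ does not split. The even Clifford algebra of $W$ ramifies exactly at $\Sigma$ and at the definite real place, so $\#\Sigma$ is odd. Let $P_v^+$ be the pro-unipotent radical of $P_v$, and $\oP_v=P_v/P_v^+$. Up to a power of $q_v$, the integer $e'(P_v)$ is $\#\Sp_4(q_v)/\#\oP_v$ ([PY3], 2.3). The local Dynkin diagrams give three possibilities:

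\vskip1mm
\ni$\bullet$ $v\notin\Sigma$, $P_v$ is hyperspecial, $\oP_v=\Sp_4(q_v)$ and $e'(P_v)=1$;

\ni$\bullet$ $v\in\Sigma$, $\oP_v=\SL_2(q_v^2)$ and $e'(P_v)=q_v^2-1$;

\ni$\bullet$ $\#\oP_v$ is a product of factors $q_v$ and $q_v\pm1$.
\vskip1mm

In the third case the odd part of $q_v^2+1$ divides $e'(P_v)$, and so divides $225$ by \eqref{vol}. As $q_v^2+1$ is divisible by neither $3$ nor $4$, it divides $50$. Then $q_v=2$, $3$ or $7$, and $k$ has no prime of such a norm. So only the first two cases occur.

The spinor norm embeds $\oGa/\oLa$ in $k^\times/k^{\times2}$. Its values are totally positive, and have even valuation outside $\Sigma$. Since $k$ has narrow class number $1$, the index $[\oGa:\oLa]$ divides $2^{\#\Sigma}$. By \eqref{vol},
$$M:=\frac{2^{\#\Sigma}}{\mu(\oLa)}=14400\prod_{v\in\Sigma}\frac2{q_v^2-1}$$
is an integral multiple of $m\,[\oGa:\Gamma]$. In particular it is an integer, and $M\ge3$. The norms of the primes of $k$ are $4,5,9,11,19,29,31,41,49,\dots$, and only the following possibilities remain.
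$$\begin{array}{ccccccccc}
(q_v)_{v\in\Sigma}:&4&5&9&11&19&31&49&(4,5,9)\\
M:&1920&1200&360&240&80&30&12&4.
\end{array}$$
We write $u$ and $w$ for the places of norm $4$ and $5$.

\no{6.3} We need one explicit torsion element.

\begin{lemm}\label{five}
If $w\in\Sigma$, then $\Lambda\cap P_w^+$ contains an element of order $5$.
\end{lemm}

\begin{proof}
Let $\varepsilon$ be a unit of $k$ which is negative exactly at the indefinite real place. Let $L_2$ be $\bZ[\zeta_5]$ with the quadratic form $\varepsilon x\bar x$. Let $L_3$ be the totally definite ternary lattice over the integers of $k$ with the form
$$x^2+y^2+z^2+xy+\tfrac{1+\sqrt5}2\,yz\qquad\text{or}\qquad x^2+xy+y^2+2z^2,$$
according as $\#\Sigma=1$ or $3$. Up to a unit, $L=L_2\perp L_3$ has half-discriminant $\sqrt5$ or $6\sqrt5$. Its stabilizer $P'_v$ in the spin group is therefore hyperspecial for $v\notin\Sigma$.

For $v\in\Sigma$, $L_v$ is the orthogonal sum of a unimodular quaternary lattice and a line on which the form represents a uniformizer. At the places over $2$ and $3$, the quaternary lattice is the sum of the anisotropic plane $L_2$ and a hyperbolic plane. So the spin group does not split there. By parity, it does not split at $w$ either. Hence ${\rm Spin}(L\otimes k)\cong G$, and $P_v'$ has reductive quotient $\SL_2(q_v^2)$ for $v\in\Sigma$.

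Let $\zeta_5$ act by multiplication on $L_2$ and trivially on $L_3$. It acts trivially on the quotient of $L/\sqrt5L$ by its radical. So its lift of order $5$ to $G(k)$ lies in every $P'_v$, and in $P_w'^+$.

Finally, $P'_v$ and $P_v$ are conjugate under $\SO(W)(k_v)$, and their normalizers have all units among their spinor norms. Every totally positive element of $k$ is a spinor norm from $\SO(W)(k)$, and the narrow class number is $1$. By strong approximation for $G$, the families $(P'_v)$ and $(P_v)$ are therefore conjugate under $\SO(W)(k)$.
\end{proof}

If $\#\Sigma=3$, then $m=4$ and $\Gamma=\oGa$, and the lemma contradicts Proposition \ref{comp}(ii). So $\Sigma$ consists of one place, and $\mu(\oLa)=2/M$.

\no{6.4} The group $G$ has the congruence subgroup property. Indeed, it is of type $B_2$ and of real rank $2$, so its congruence kernel is central [Rap]. The kernel is then dual to the metaplectic kernel, which is trivial because $\Sp_4(\mathbb R)$ is not simply connected; see [PR2], 3.5 and Theorems 2 and 3. Thus $P=\prod_vP_v$ is the profinite completion of $\Lambda$.

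Let $U$ and $U'$ be the closures in $P$ of the inverse images in $\Lambda$ of $\Gamma$ and $N$. Then $U'$ is normal in $U$. By 6.2, Proposition \ref{primes}, and Proposition \ref{comp}(iv) with 2.1, we have respectively:
\begin{gather}
m\,[P:U]\ \text{divides}\ M;\label{c1}\\
\text{no prime $p\ge13$ divides}\ [P:U'];\label{c2}\\
2[P:U']/M=\mu(N\cap\oLa)\ \text{is an integer}\ \ge2.\label{c3}
\end{gather}

Let $H_v$ and $H_v'$ be the images of $U$ and of $U'\cap P_v$ in $\oP_v$. Then $H'_v$ is normal in $H_v$. The group $\oP_v$ is quasi-simple, and its order is divisible by a prime $p_v\ge13$. For $q_v=4,5,9,11,49$ we take $p_v=17,13,41,61,1201$, and otherwise we take the residue characteristic. By \eqref{c2}, $p_v$ divides $\#H'_v$. So if $H_v=\oP_v$, then $H'_v=\oP_v$.

\no{6.5} We claim that $H_v=\oP_v$ for every $v\ne u$.

The index of $H_v$ divides $[P:U]$, so it is at most $M/3\le640$. For $q\ge4$, a proper subgroup of $\Sp_4(q)$ has index at least $(q^4-1)/(q-1)$, and a proper subgroup of $\SL_2(q^2)$ has index at least $q^2+1$ ([KL], Table 5.2.A). This settles the places $v\notin\Sigma$ with $q_v\ge9$, and $v\in\Sigma$ with $q_v\ge11$.

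In the remaining cases, including $v=u$, a maximal subgroup of $\oP_v$ of order divisible by $p_v$ has index $q_v^2(q_v^2-1)/2$. For $\SL_2(16)$, $\SL_2(25)$ and $\SL_2(81)$ it is the normalizer of a non-split torus, by Dickson's theorem. For $\Sp_4(4)$ and $\Sp_4(5)$ it has the form $\SL_2(q_v^2).2$; see [At]. This index is $120$, $300$ or $3240$ for $q_v=4$, $5$ or $9$.

So the claim can fail only for $v=w$. Then \eqref{c1} forces $M=1200$, $m=4$ and $[P:U]=300$. Hence $U$ is the full inverse image of $H_w$, and it contains the element of Lemma \ref{five}. This contradicts Proposition \ref{comp}(ii).

\no{6.6} Next we show that $U'\supset P_v$ for $v\ne u$. Let $p$ be the residue characteristic, which is odd, and put $q=q_v$. The successive quotients of the Moy-Prasad filtration of $P_v^+$ are copies of $\mathfrak{sp}_4(\bF_q)$ if $v\notin\Sigma$. If $v\in\Sigma$, they are alternately the orthogonal module $\bF_q^4$ and $\mathfrak{sl}_2(\bF_{q^2})$. All of these are irreducible $\bF_p[\oP_v]$-modules, of order divisible by $q^4$.

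As $H_v=\oP_v$ and $q^4$ does not divide $M$, the group $U$ projects onto $P_v$. So $U'\cap P_v$ is normal in $P_v$. The quotient is a $p$-group, because $H'_v=\oP_v$. It is trivial, because $P_v$ has no chief factor of order $p$.

We may therefore regard $U$ and $U'$ as subgroups of $P_u$, and put $i=[P_u:U']$. If $H_u=\oP_u$, then $i$ is a power of $2$, contrary to \eqref{c3}. So $120$ divides $[P:U]$ by 6.5, and \eqref{c1} leaves only $M=1920$, $1200$ and $360$.

Let $M=1200$ or $360$. Then $\oP_u=\Sp_4(4)$, and $H_u$ has index at most $3$ in a subgroup $\SL_2(16).2$. So $H_u$ contains $\SL_2(16)$. So does its normal subgroup $H'_u$, whose order is divisible by $17$. The odd part of $i$ is therefore $15$. As $25$ or $9$ divides $M$, this contradicts \eqref{c3}.

\no{6.7} There remains the case $\Sigma=\{u\}$, where $M=1920$ and $\oP_u=\SL_2(16)$. Here \eqref{c3} requires $i\ge1920$. We will show that $i\le960$.

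Over an unramified extension $G$ becomes $\Sp_4$, and $P_u$ corresponds to the non-special vertex. Let $\fg_s$, for $s\ge1$, be the quotient of depth $s/2$ in the Moy-Prasad filtration. The $\fg_s$ are $\bF_4$-vector spaces, and the group commutator induces the Lie bracket $\fg_s\times\fg_{s'}\to\fg_{s+s'}$. Extend scalars to $\overline\bF_2$. For odd $s$, the space $\fg_s$ is then the sum of the short root spaces. For even $s$, it is the sum of the long root spaces and the Lie algebra $\mathfrak t$ of a maximal torus.

By \eqref{c2}, $U'$ contains a subgroup $A$ of order $17$. A generator has eigenvalues $\zeta^{\pm1}$ and $\zeta^{\pm4}$ in the two factors $\SL_2$ of the reductive quotient, with $\zeta$ of order $17$. So no root is trivial on $A$. Hence in the decomposition $\fg_s=\fg_s^A\oplus[\fg_s,A]$, the second summand is the sum of the root spaces. The first is zero for odd $s$, and for even $s$ it is a form of $\mathfrak t$ with $16$ elements.

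The subgroup of $\fg_s$ determined by $U$ is an $A$-submodule, of index at most $2^7$ by \eqref{c1}. A nontrivial irreducible $\bF_2[A]$-module has $2^8$ elements, so this subgroup contains $[\fg_s,A]$. As $[U,A]\subset U'$, the subgroup $\fg'_s$ determined by $U'$ contains $[\fg_s,A]$ as well.

Now $[\fg'_s,\fg'_{s'}]\subset\fg'_{s+s'}$, and the bracket of two opposite root spaces is spanned by the coroot. The coroots of the long roots span $\mathfrak t$. So $\fg'_s=\fg_s$ for even $s\ge4$, and hence for all $s\ne2$. The coroot of a short root is nonzero in $\mathfrak t$. So $[\fg_1,\fg_1]$ contains an $\bF_4$-line of $\fg_2^A$, and $\fg_2'$ has index at most $4$ in $\fg_2$. We conclude that
$$i\le4\cdot\#\SL_2(16)/17=960.$$
This contradiction shows that ${\bf Q}^3$ is not a factor of $X_u$. Theorems 1 and 2 are proved.

\sect{References}
{\small\parindent0pt\parskip1.2mm

[AF] J.\,V.\,Armitage and A.\,Fr\"ohlich, {\it Classnumbers and unit signatures}, Mathematika {\bf 14}(1967), 94--98.

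[At] J.\,H.\,Conway et al., {\it Atlas of finite groups}, Oxford Univ.\,Press (1985).

[B] A.\,Borel, {\it Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann.\,Sc.\,Norm.\,Sup.\,Pisa (4) {\bf 8}(1981), 1--33.

[BCG] I.\,Bauer, F.\,Catanese and F.\,Grunewald, {\it The classification of surfaces with $p_g=q=0$ isogenous to a product of curves}, Pure Appl.\,Math.\,Q. {\bf 4}(2008), 547--586.

[Be] M.\,Belolipetsky, {\it On volumes of arithmetic quotients of $\SO(1,n)$}, Ann.\,Sc.\,Norm.\,Sup.\,Pisa (5) {\bf 3}(2004), 749--770; {\it Addendum}, ibid.\ {\bf 6}(2007), 263--268.

[BP] A.\,Borel and G.\,Prasad, {\it Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ.\,Math.\,IHES {\bf 69}(1989), 119--171.

[BU] G.\,Baldi and E.\,Ullmo, {\it Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann.\,of Math. {\bf 197}(2023), 159--220.

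[Co] K.\,Corlette, {\it Archimedean superrigidity and hyperbolic geometry}, Ann.\,of Math. {\bf 135}(1992), 165--182.

[DM] P.\,Deligne and G.\,D.\,Mostow, {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ.\,Math.\,IHES {\bf 63}(1986), 5--89.

[Dz] A.\,D\v zambi\'c, {\it Varieties of general type with the same Betti numbers as $\bP^1\times\bP^1\times\dots\times\bP^1$}, arXiv:1411.3384.

[E] V.\,Emery, {\it On compact hyperbolic manifolds of Euler characteristic two}, arXiv:1304.3509.

[EG] H.\,Esnault and M.\,Groechenig, {\it Cohomologically rigid local systems and integrality}, Selecta Math. {\bf 24}(2018), 4279--4292.

[EK] V.\,Emery and I.\,Kim, {\it Quaternionic hyperbolic lattices of minimal covolume}, Forum Math.\,Sigma {\bf 10}(2022).

[F] E.\,Friedman, {\it Analytic formulas for the regulator of a number field}, Invent.\,Math. {\bf 98}(1989), 599--622.

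[GrS] P.\,Griffiths and W.\,Schmid, {\it Locally homogeneous complex manifolds}, Acta Math. {\bf 123}(1969), 253--302.

[GS] M.\,Gromov and R.\,Schoen, {\it Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ.\,Math.\,IHES {\bf 76}(1992), 165--246.

[KL] P.\,Kleidman and M.\,Liebeck, {\it The subgroup structure of the finite classical groups}, Cambridge Univ.\,Press (1990).

[Kl] B.\,Klingler, {\it Sur la rigidit\'e de certains groupes fondamentaux, l'arithm\'eticit\'e des r\'eseaux hyperboliques complexes, et les ``faux plans projectifs''}, Invent.\,Math. {\bf 153}(2003), 105--143.

[Marg] G.\,A.\,Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer (1991).

[Mart] J.\,Martinet, {\it Petits discriminants des corps de nombres}, London Math.\,Soc.\,Lecture Note Ser. {\bf 56}(1982), 151--193.

[P] G.\,Prasad, {\it Volumes of $S$-arithmetic quotients of semi-simple groups}, Publ.\,Math.\,IHES {\bf 69}(1989), 91--117.

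[PR1] G.\,Prasad and A.\,S.\,Rapinchuk, {\it Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ.\,Math.\,IHES {\bf 109}(2009), 113--184.

[PR2] G.\,Prasad and A.\,S.\,Rapinchuk, {\it Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

[PY1] G.\,Prasad and S.-K.\,Yeung, {\it Fake projective planes}, Invent.\,Math. {\bf 168}(2007), 321--370; {\it Addendum}, ibid.\ {\bf 182}(2010), 213--227.

[PY2] G.\,Prasad and S.-K.\,Yeung, {\it Arithmetic fake projective spaces and arithmetic fake Grassmannians}, Amer.\,J.\,Math. {\bf 131}(2009), 379--407.

[PY3] G.\,Prasad and S.-K.\,Yeung, {\it Nonexistence of arithmetic fake compact hermitian symmetric spaces of type other than $A_n$ $(n\le4)$}, J.\,Math.\,Soc.\,Japan {\bf 64}(2012), 683--731; arXiv:0807.2077.

[PY4] G.\,Prasad and S.-K.\,Yeung, {\it Arithmetic fake compact Hermitian symmetric spaces of type $A_3$}, arXiv:2306.09605.

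[Rag] M.\,S.\,Raghunathan, {\it Discrete subgroups of Lie groups}, Springer (1972).

[Rap] A.\,S.\,Rapinchuk, {\it Congruence subgroup problem for algebraic groups: old and new}, Ast\'erisque {\bf 209}(1992), 73--84.

[S] C.\,Simpson, {\it Higgs bundles and local systems}, Publ.\,Math.\,IHES {\bf 75}(1992), 5--95.

[T] H.\,Tango, {\it On morphisms from projective space $\bP^n$ to the Grassmann variety $\Gr(n,d)$}, J.\,Math.\,Kyoto Univ. {\bf 16}(1976), 201--207.

[Y] S.-K.\,Yeung, {\it Integrality and arithmeticity of co-compact lattice corresponding to certain complex two-ball quotients of Picard number one}, Asian J.\,Math. {\bf 8}(2004), 107--130; {\it Erratum}, ibid.\ {\bf 13}(2009), 283--286.

}
\end{document}
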